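\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\title[Platonic ground states and Steiner's conjecture]{On Platonic ground
states of a limit Willmore functional and Steiner's conjecture for the
icosahedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the regular icosahedron encloses more volume than any other
convex polyhedron of the same surface area with at most twelve vertices. This
is the last case of Steiner's conjecture of 1842 on the Platonic solids. We
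obtain it from an isoperimetric inequality in terms of the numbers of vertices
and faces, conjectured by L.~Fejes T\'oth, which is sharp for all five solids.
As a consequence, among convex polyhedra with no more vertices and faces, each
Platonic solid is the exact ground state of the $\Gamma$-limit of curvature
penalized Willmore functionals under a sufficiently large pressure. The method
also applies to simplicial polytopes in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation: Faceted shells with few corners}

Olbermann \cite{Olb} has studied the Willmore functional with a penalty on the
area where the surface is not flat, as a model for polyhedral vesicles. On
graphs, and for a large penalty, he found the $\Gamma$-limit
$2\int(|\kappa_1|+|\kappa_2|)\dd\HH^2$, extended to surfaces whose curvature is
a measure. On the boundary of a polyhedron $P$ only the jump part of this
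functional remains. It equals
\begin{equation}\label{eq:F}
\F(P)=2\sum_{\text{edges}}\ell\,\theta\,,
\end{equation}
where $\ell$ is the length of an edge and $\theta$ is the angle between the
outer normals of the two adjacent faces.

This energy alone does not select polyhedra. By the recent proofs of
Minkowski's inequality without convexity \cite{FM,LL,LW}, the round sphere
minimizes it among smooth closed embedded surfaces of given area. Many real
shells, however, can form only a limited number of corners. We therefore bound
the numbers of vertices and faces, fix the area $A(P)$, let a pressure $\Pi$
act on the enclosed volume $V(P)$, and ask whether
\begin{equation}\label{eq:energy}
\F(P)-\Pi\,V(P)
\end{equation}
is minimized by the Platonic solids. A positive answer for all large $\Pi$
requires these solids to maximize the volume. That is a conjecture of Steiner
\cite{Steiner}. To our knowledge it has remained open for the icosahedron,
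which is the case of twelve corners.

\subsection{Statement of main result}

All polyhedra and polytopes are compact and convex and have interior points.
For integers $v,f\geq 4$ we write $e=v+f-2$ and
\[
B(v,f)=e\,\sin\frac{\pi f}{e}
\left(\tan^2\frac{\pi f}{2e}\,\tan^2\frac{\pi v}{2e}-1\right).
\]

\begin{theorem}\label{thm:main}
Let $P\subset\R^3$ be a convex polyhedron with at most $v$ vertices and at most
$f$ faces.
\begin{itemize}
\item[(i)] We have
\begin{equation}\label{eq:main}
\frac{A(P)^3}{V(P)^2}\geq 9\,B(v,f)\,.
\end{equation}
\item[(ii)] Equality holds if and only if $P$ is a Platonic solid with $v$
vertices and $f$ faces.
\end{itemize}
\end{theorem}

A polyhedron with at most $v$ vertices has at most $2v-4$ faces. So it satisfies
\begin{equation}\label{eq:vertex}
\frac{A(P)^3}{V(P)^2}\geq\frac{27\sqrt3}{2}\,(v-2)
\left(3\tan^2\frac{\pi v}{6(v-2)}-1\right).
\end{equation}
For $v=12$ the right hand side is $270\sqrt3\,(7-3\sqrt5)\approx136.46$, and
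only the regular icosahedron attains it.

For a Platonic solid $R$, let $\A_R$ be the class of convex polyhedra that have
the same area as $R$, no more vertices than $R$, and no more faces than $R$.
The condition on the faces is redundant for the octahedron and the icosahedron.
The condition on the vertices is redundant for the cube and the dodecahedron.

\begin{theorem}\label{thm:ground}
For every Platonic solid $R$ there is $\Pi_0<\infty$ such that, for all
$\Pi>\Pi_0$, the minimizers of \eqref{eq:energy} in $\A_R$ are exactly the
congruent copies of $R$.
\end{theorem}

In dimension $d\geq3$, let $A$ and $V$ denote surface area and volume, and let
$\sigma_d=\HH^{d-1}(S^{d-1})$. Let $T_d(\omega)$ be the measure of a regular
$(d-1)$-simplex that touches $S^{d-1}$ at its center and subtends the solid
angle $\omega$ at the origin.

\begin{theorem}\label{thm:higher}
If $P\subset\R^d$ is a simplicial polytope with at most $m$ facets, then
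\[
\frac{A(P)^d}{V(P)^{d-1}}\geq d^{d-1}\,m\,T_d\!\left(\frac{\sigma_d}{m}\right),
\]
with equality if and only if $P$ is regular and has $m$ facets. In particular,
up to similarity, the regular $600$-cell is the only minimizer of $A^4/V^3$
among simplicial $4$-polytopes with at most $600$ facets.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] The new step is Proposition \ref{prop:key}, which replaces each face
by a polygon with no more sides. The estimates that we then apply to these
polygons (the planar case of Lemma \ref{lem:moment}, and Proposition
\ref{prop:b}) are due to L.~Fejes T\'oth, following Goldberg
\cite{Goldberg,FT48,FT}. We include proofs because we need the cases of
equality and near equality.
\item[(ii)] Proposition \ref{prop:key} uses a positive eigenvector of the
Hessian of the volume. The spectral theory of this Hessian goes back to Hilbert
and Alexandrov. See Izmestiev \cite{Izm} for polytopes that are not simple, and
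Shenfeld and van Handel \cite{SvH} for its combination with the
Perron--Frobenius theorem and with Minkowski's inequality on the facets. In
\cite{SvH} the eigenvalue problem is weighted so that the positive eigenvector
is known in advance. We weight it by the areas of the facets, and the unknown
eigenvector supplies the comparison polygons.
\item[(iii)] We treat convex polyhedra only. The threshold $\Pi_0$ is not
explicit, and we do not know whether Theorem \ref{thm:ground} remains true for
$\Pi=0$.
\end{itemize}
\end{remark}

\subsection{Scientific context}

Icosahedral virus capsids have twelve five-fold sites \cite{CK}, which turn
into corners as the shell buckles \cite{LMN}. Platonic shapes also appear in
simulations of shells with a hard and a soft component \cite{VSO}, which were
the motivation for \cite{Olb}.

Steiner conjectured that each Platonic solid minimizes $A^3/V^2$ within its
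combinatorial type. The tetrahedron had been treated by L'Huilier, and Steiner
settled the octahedron by symmetrization. Lindel\"of \cite{Lin} and Minkowski
showed that the best polyhedron with prescribed face normals is circumscribed
about a sphere. On this basis Goldberg \cite{Goldberg} proposed, and L.~Fejes
T\'oth \cite{FT48} proved, the case $v=2f-4$ of \eqref{eq:main}, which settles
the cube and the dodecahedron. Fejes T\'oth also established \eqref{eq:main}
for circumscribed polyhedra, and conjectured \eqref{eq:main} and
\eqref{eq:vertex} in general. By the work of Steinitz \cite{Steinitz}, some
combinatorial types contain no circumscribed polyhedron at all. We refer to
\cite[Chapter V]{FT} and \cite{Florian} for the history of these problems.

\subsection{Comparison to the analogous planar problem}

For a convex polygon with $k$ sides and exterior angles $\theta_i$, the
analogue of \eqref{eq:F} is the constant $4\pi$, so only the isoperimetric
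problem is left. Moving the sides parallel to themselves until they touch the
unit circle gives
\[
\frac{(\text{perimeter})^2}{\text{area}}
\geq4\sum_{i=1}^k\tan\frac{\theta_i}{2}\geq4k\tan\frac\pi k\,.
\]
This operation preserves the number of vertices.

In space it does not, because a vertex of degree five splits in general into
three vertices. A polyhedron of icosahedral type can thus turn into one with
$20$ faces and $36$ vertices, and one obtains only the lower bound
$9B(36,20)\approx132.87$. We will instead move the face planes to distances
given by the eigenvector mentioned above, and cut each plane only by the planes
that were adjacent to it in $P$. The resulting polygons need not fit together,
but triangles remain triangles. Their central projections still cover the
sphere, and their total area is controlled by $A^3/V^2$.

\subsection{Some notation, plan of the paper}

Let $P\subset\R^d$, $d\geq3$, be a polytope with facets $F_1,\dots,F_N$, outer
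unit normals $\nu_i$ and facet areas $a_i$. We write $i\sim j$ if $F_i\cap F_j$
has dimension $d-2$, and then set $\ell_{ij}=\HH^{d-2}(F_i\cap F_j)$. Whenever
$\nu_j\neq\pm\nu_i$, we define $\theta_{ij}\in(0,\pi)$ and the unit vector
$\eta_{ij}\in\nu_i^\perp$ by
\[
\nu_j=\cos\theta_{ij}\,\nu_i+\sin\theta_{ij}\,\eta_{ij}\,.
\]
We identify $F_i$ with its orthogonal projection to
$\nu_i^\perp\simeq\R^{d-1}$. Its own facets have the measures $\ell_{ij}$ and
the outer normals $\eta_{ij}$, $j\sim i$. Lebesgue measure is denoted by
$|\cdot|$. For $Q\subset\R^{d-1}$ we set
\[
\omega(Q)=\int_Q w(y)\dd y\,,\qquad w(y)=(1+|y|^2)^{-d/2}\,.
\]
If $Q\subset\nu^\perp$ with $|\nu|=1$, then $\omega(Q)$ is the measure of the
central projection of $\nu+Q$ to $S^{d-1}$. It is less than $\sigma_d/2$ for
bounded $Q$.

Section \ref{sec:prelim} states the classical results that we use. The
comparison polygons are constructed and estimated in Section \ref{sec:aux}.
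Theorems \ref{thm:main} and \ref{thm:higher} are proved in Section
\ref{sec:main}, and Theorem \ref{thm:ground} in Section \ref{sec:ground}. One
computation is postponed to the appendix.

\section{Preliminaries}\label{sec:prelim}

In this section $n\geq2$.

\subsection{The inequalities of Brunn and Minkowski}

\begin{theorem}[Theorems 7.1.1 and 7.2.1 in \cite{Sch}]\label{thm:BM}
\leavevmode
\begin{itemize}
\item[(i)] For convex bodies $K_0,K_1\subset\R^n$ and $t\in[0,1]$,
\[
|(1-t)K_0+tK_1|^{1/n}\geq(1-t)|K_0|^{1/n}+t|K_1|^{1/n}\,.
\]
\item[(ii)] Let $F\subset\R^n$ be a polytope whose facets have the measures
$\ell_j$ and the outer unit normals $\eta_j$. If
$Q=\{y:y\cdot\eta_j\leq s_j\text{ for all }j\}$ has interior points, then
\[
\sum_j\ell_js_j\geq n\,|F|^{(n-1)/n}\,|Q|^{1/n}\,,
\]
and equality implies that $Q$ is homothetic to $F$.
\end{itemize}
\end{theorem}

Part (ii) is Minkowski's first inequality, combined with the fact that $s_j$
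bounds the support function of $Q$ at $\eta_j$.

\subsection{First variation of the volume}

\begin{theorem}[see Lemma 7.5.3 in \cite{Sch}]\label{thm:first}
Let $u_1,\dots,u_K\in S^{n-1}$ be distinct and not contained in a closed
hemisphere, and let $W(s)=\{y:y\cdot u_k\leq s_k\text{ for all }k\}$. On the
open set of those $s\in\R^K$ for which $W(s)$ has interior points, the function
$s\mapsto|W(s)|$ is differentiable, and
\[
\frac{\partial}{\partial s_k}|W(s)|
=\HH^{n-1}\big(W(s)\cap\{y\cdot u_k=s_k\}\big)\,.
\]
\end{theorem}

The cited lemma gives all directional derivatives. Differentiability follows
because the function is locally Lipschitz.

\section{Some auxiliary lemmas}\label{sec:aux}

\subsection{Second variation and the principal eigenvector}

We fix a polytope $P\subset\R^d$ and write $A=A(P)$, $V=V(P)$. Define a
symmetric $N\times N$ matrix $L$ by
\[
(Lh)_i=\sum_{j\sim i}\ell_{ij}\,
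\frac{h_j-h_i\cos\theta_{ij}}{\sin\theta_{ij}}\,.
\]
The next lemma is the infinitesimal Brunn--Minkowski inequality, compare
\cite{Izm}. We give the proof, since it is essential here that $P$ need not be
simple.

\begin{lemma}\label{lem:hess}
For every $h\in\R^N$,
\[
V\;h\cdot Lh\leq\frac{d-1}{d}\Big(\sum_ia_ih_i\Big)^2\,.
\]
\end{lemma}

\begin{proof}
Let $g_i(t)=\max_{x\in P}x\cdot\nu_i+th_i$, and for small $|t|$ let
\[
P_t=\{x:x\cdot\nu_i\leq g_i(t)\text{ for all }i\}\,,\qquad
F_i(t)=P_t\cap\{x\cdot\nu_i=g_i(t)\}\,.
\]
By Theorem \ref{thm:first}, the volume $V(t)$ of $P_t$ satisfies
$V'(t)=\sum_ih_ia_i(t)$, where $a_i(t)=\HH^{d-1}(F_i(t))$. We claim that
$a_i'(0)=(Lh)_i$.

A constraint with $\nu_j=-\nu_i$ is inactive on $F_i(t)$. Hence the projection
of $F_i(t)$ to $\nu_i^\perp$ is given by
\[
y\cdot\eta_{ij}\leq r_j(t):=
\frac{g_j(t)-g_i(t)\cos\theta_{ij}}{\sin\theta_{ij}}
\qquad(\nu_j\neq\pm\nu_i)\,.
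\]
For each vector $u$ that occurs among the $\eta_{ij}$, set
$s_u(t)=\min\{r_j(t):\eta_{ij}=u\}$. This is a Lipschitz function of $t$. We
apply Theorem \ref{thm:first} in $\nu_i^\perp$. If
$F_i\cap\{y\cdot u=s_u(0)\}$ is $\HH^{d-2}$-null, the partial derivative of the
area with respect to $s_u$ vanishes at $t=0$. Otherwise this set corresponds to
a $(d-2)$-face of $P$, which lies in exactly two facets. Then the minimum in
$s_u(0)$ is attained by a single $j$, we have $j\sim i$, and $s_u=r_j$ near
$t=0$. Every $j\sim i$ arises in this way. Thus
$a_i'(0)=\sum_{j\sim i}\ell_{ij}r_j'(0)=(Lh)_i$, and $V''(0)=h\cdot Lh$.

Since $P_{(1-\tau)t_0+\tau t_1}\supset(1-\tau)P_{t_0}+\tau P_{t_1}$, Theorem
\ref{thm:BM} (i) shows that $V(t)^{1/d}$ is concave. Therefore
$V(0)V''(0)\leq\frac{d-1}{d}V'(0)^2$.
\end{proof}

\begin{lemma}\label{lem:perron}
There are $h\in(0,\infty)^N$ and $c\in\big(0,\frac{A}{dV}\big]$ such that
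\begin{equation}\label{eq:eigen}
(Lh)_i=(d-1)\,c\,a_ih_i\qquad\text{for all }i\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $(d-1)c$ be the maximum of $h\cdot Lh$ under the constraint
$\sum_ia_ih_i^2=1$. It is positive, because for $h=(1,\dots,1)$ we have
$h\cdot Lh=\sum_i\sum_{j\sim i}\ell_{ij}\tan(\theta_{ij}/2)>0$.

The off-diagonal entries of $L$ are non-negative. After taking absolute values,
we may therefore assume that a maximizer $h$ has non-negative entries. It
satisfies \eqref{eq:eigen}. If $h_i=0$, then \eqref{eq:eigen} gives $h_j=0$ for
all $j\sim i$. The adjacency graph of the facets is connected, so this would
force $h=0$. Hence all $h_i$ are positive.

Finally, Lemma \ref{lem:hess} and the Cauchy--Schwarz inequality give
\[
(d-1)\,c\,V\leq\frac{d-1}{d}\Big(\sum_ia_ih_i\Big)^2\leq\frac{d-1}{d}\,A\,.
\qedhere
\]
\end{proof}

\subsection{The comparison facets}

With $h$ and $c$ from Lemma \ref{lem:perron}, we set
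\begin{equation}\label{eq:Q}
s_{ij}=\frac{h_j/h_i-\cos\theta_{ij}}{\sin\theta_{ij}}\,,\qquad
Q_i=\{y\in\nu_i^\perp:\ y\cdot\eta_{ij}\leq s_{ij}\text{ for all }j\sim i\}\,.
\end{equation}
The set $Q_i$ may be empty or degenerate. It is bounded, since it is defined by
the same normals as $F_i$, and it has at most as many facets as $F_i$.

\begin{proposition}\label{prop:key}
\leavevmode
\begin{itemize}
\item[(i)] $|Q_i|\leq c^{d-1}a_i$, with equality only if $Q_i$ is a translate
of $cF_i$. In particular,
\begin{equation}\label{eq:key}
\sum_i|Q_i|\leq c^{d-1}A\leq\frac{A^d}{(dV)^{d-1}}\,.
\end{equation}
\item[(ii)] $\sum_i\omega(Q_i)\geq\sigma_d$.
\item[(iii)] $\arctan s_{ij}+\arctan s_{ji}=\theta_{ij}$ whenever $i\sim j$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We may assume $|Q_i|>0$. Dividing \eqref{eq:eigen} by $h_i$ and using
Theorem \ref{thm:BM} (ii) with $n=d-1$, we get
\[
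(d-1)\,c\,a_i=\sum_{j\sim i}\ell_{ij}s_{ij}
\geq(d-1)\,a_i^{\frac{d-2}{d-1}}\,|Q_i|^{\frac1{d-1}}\,.
\]
This gives the bound and its equality case. Summing over $i$ and using
$c\leq A/(dV)$ yields \eqref{eq:key}.

(ii) Let $\xi\in S^{d-1}$, and choose $i$ so that $\xi\cdot\nu_i/h_i$ is
maximal. The maximum is positive, since $P$ is bounded. Write
$\xi/(\xi\cdot\nu_i)=\nu_i+y$ with $y\in\nu_i^\perp$. For $j\sim i$,
\[
\cos\theta_{ij}+\sin\theta_{ij}\,y\cdot\eta_{ij}
=\frac{\xi\cdot\nu_j}{\xi\cdot\nu_i}\leq\frac{h_j}{h_i}\,.
\]
Hence $y\in Q_i$. So the central projections of the sets $\nu_i+Q_i$ cover
$S^{d-1}$.

(iii) Write $\theta=\theta_{ij}$ and $\tau=h_j/h_i$. Then
$(1+\ii s_{ij})\sin\theta=\ii(\tau-\exp(\ii\theta))$, and the same holds for
$s_{ji}$ with $\tau^{-1}$ in place of $\tau$. Consequently
\[
(1+\ii s_{ij})(1+\ii s_{ji})\sin^2\theta
=(\tau+\tau^{-1}-2\cos\theta)\exp(\ii\theta)\,.
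\]
The first factor on the right is positive, and the sum of the two arctangents
lies in $(-\pi,\pi)$. Comparing arguments proves (iii).
\end{proof}

\subsection{Solid angles}

Let $n=d-1$. In this subsection $\CC$ is either the class of $n$-simplices in
$\R^n$ or, for $n=2$ and a fixed $k\geq3$, the class of convex polygons with at
most $k$ sides. We call a member of $\CC$ \emph{standard} if it is a regular
simplex, respectively a regular $k$-gon, with center $0$. Let $G_\CC(a)$ be the
value of $\omega$ on a standard member of measure $a$, and let $G_\CC(0)=0$.

If $Q^1$ is standard with $|Q^1|=1$, all its facets have the same distance from
$0$. It follows that $G_\CC'(a)$ is the mean value of $w(a^{1/n}y)$ over
$y\in\partial Q^1$, which decreases strictly from $1$ to $0$. So $G_\CC$ has an
inverse $T_\CC:[0,\sigma_d/2)\to[0,\infty)$ that is strictly increasing and
strictly convex. For simplices, $T_\CC=T_d$.

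\begin{lemma}\label{lem:moment}
\leavevmode
\begin{itemize}
\item[(i)] For $Q\in\CC$ we have $|Q|\geq T_\CC(\omega(Q))$, with equality only
if $Q$ is standard.
\item[(ii)] If $Q^l\in\CC$, $|Q^l|\to a>0$ and $\omega(Q^l)\to G_\CC(a)$, then
along a subsequence the vertices of $Q^l$ converge to those of a standard
member of measure $a$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $a>0$, set $\mu=G_\CC'(a)\in(0,1)$, and consider
\[
J(Q)=\omega(Q)-\mu|Q|=\int_Q(w-\mu)\dd y\,.
\]
The supremum of $J$ over $\CC$ is positive and finite.

\emph{Step 1: Compactness.} Suppose $J(Q)\geq\varepsilon>0$. Then
$|Q|\leq\sigma_d/\mu$, and $Q$ meets the ball $\{w>\mu\}$ in a convex set of
measure at least $\varepsilon$. This convex set contains a ball whose radius is
bounded below in terms of $\varepsilon$, $\mu$ and $n$. By convexity and the
bound on $|Q|$, the set $Q$ lies in a fixed bounded set. Thus, along a
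subsequence, the vertices of any maximizing sequence converge, and the convex
hull of their limits is a maximizer in $\CC$.

\emph{Step 2: Maximizing polygons are standard.} Let $Q$ be a maximizer and $S$
one of its sides. Translating and rotating the line through $S$ shows that
$\int_S(w-\mu)g\dd\HH^1=0$ for every affine function $g$.

First let $g$ be the signed distance from the midpoint of $S$. Along the line,
$w$ decreases strictly with the distance from the foot of the perpendicular
from $0$. So this foot must be the midpoint of $S$. As this holds for every
side, all vertices have the same distance $r$ from $0$.

Now let $g=1$, and let $s$ be the distance of $S$ from $0$. We obtain
\[
\mu=\int_0^1\big(1+(1-t^2)s^2+t^2r^2\big)^{-3/2}\dd t\,.
\]
The right hand side is strictly decreasing in $s$. Hence all sides have the
same length, and $Q$ is regular with center $0$. The formula also shows that
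$w<\mu$ near the vertices. If $Q$ had fewer than $k$ sides, cutting off a small
corner would increase $J$. So $Q$ is standard.

\emph{Step 3: Maximizing simplices are standard.} Let $Q$ be a maximizer, let
$y_0,y_1$ be two of its vertices, and let $H=(y_1-y_0)^\perp$. The Steiner
symmetral of $Q$ with respect to $H$ is a simplex of the same measure. Two of
its vertices are mirror images in $H$, and the others lie in $H$. On each line
orthogonal to $H$, the integral of $w$ over a segment of given length has a
strict maximum when the midpoint is in $H$. So $Q$ equals its symmetral. Thus
$|y_0|=|y_1|$, and every other vertex is equidistant from $y_0$ and $y_1$.
Since the pair was arbitrary, $Q$ is standard.

\emph{Step 4.} The strictly concave function $t\mapsto G_\CC(t)-\mu t$ has its
maximum at $t=a$. Hence the maximizers of $J$ are exactly the standard members
of measure $a$. For $a=|Q|$ this gives $\omega(Q)\leq G_\CC(|Q|)$ together with
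the equality case, which is (i). In (ii) the sequence is maximizing, and Step 1
applies.
\end{proof}

\subsection{Geometric considerations}

Let $d=3$. Consider a right triangle in $\R^2$ with the acute angle $\varphi$
at the vertex $0$, whose leg at $0$ has length $\tan\psi$, $0\leq\psi<\pi/2$.
Its central projection is a right spherical triangle with a leg $\psi$ and the
adjacent angle $\varphi$. Denote the third angle by $\pi/2-\beta$. By Napier's
rule, $\sin\beta=\cos\psi\sin\varphi$. We call $z=(\varphi,\beta)$ the
\emph{parameter} of the triangle. It lies in the bounded convex set
\[
D=\{(\varphi,\beta):0<\beta\leq\varphi<\pi/2\}\,.
\]
The triangle has the solid angle $\varphi-\beta$ and the area
\[
b(z)=\tfrac12\tan^2\psi\,\tan\varphi
=\tfrac14\sin2\varphi\,\big(\tan^2\varphi\,\cot^2\beta-1\big)\,.
\]
On the diagonal $\beta=\varphi$ the triangle degenerates and $b=0$. A standard
$k$-gon consists of $2k$ such triangles. So for the class $\CC$ of polygons
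with at most $k$ sides,
\begin{equation}\label{eq:Tk}
T_\CC(\omega)=2k\,b\Big(\frac\pi k,\ \frac\pi k-\frac{\omega}{2k}\Big)\,.
\end{equation}
Also, since $\frac\pi2-\frac{\pi(f-2)}{2e}=\frac{\pi v}{2e}$, we have
\begin{equation}\label{eq:B}
B(v,f)=4e\,b(z(v,f))\,,\qquad z(v,f):=\frac{\pi}{2e}\,(f,f-2)\,,
\end{equation}
and $z(v,f)$ is an interior point of $D$.

\begin{proposition}\label{prop:b}
Let $z_0$ be an interior point of $D$. Then $\partial_\beta b(z_0)<0$, and
there is $\kappa>0$ such that
\[
b(z)\geq b(z_0)+\nabla b(z_0)\cdot(z-z_0)+\kappa|z-z_0|^2
\qquad\text{for all }z\in D\,.
\]
\end{proposition}

The proof is in the appendix.

\begin{lemma}\label{lem:mono}
$B(v,f)$ is strictly decreasing in $v$ and in $f$.
\end{lemma}

\begin{proof}
Let $z=z(v,f)$, and let $z'$ be $z(v+1,f)$ or $z(v,f+1)$. Then $z'\neq z$ and
$(e+1)z'=ez+z_*$, with $z_*=(0,0)$ or $z_*=(\pi/2,\pi/2)$ respectively. Let
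$\Lambda$ be the affine function tangent to $b$ at $z'$. By Proposition
\ref{prop:b}, $\Lambda(z)<b(z)$, and $\Lambda\leq0$ on the diagonal of $D$. By
continuity, $\Lambda(z_*)\leq0$. Hence
\[
(e+1)\,b(z')=e\,\Lambda(z)+\Lambda(z_*)<e\,b(z)\,.\qedhere
\]
\end{proof}

The next lemma holds for all $d\geq3$.

\begin{lemma}\label{lem:regular}
Suppose that the sets $Q_i$ are congruent standard members of one class $\CC$,
and that $|Q_i|=c^{d-1}a_i$ for all $i$. Then $P$ is a regular polytope.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:key} (i), the facets $F_i$ are congruent and regular,
and each inequality in \eqref{eq:Q} defines a facet of $Q_i$. So all $s_{ij}$
equal the common inradius of the $Q_i$. By Proposition \ref{prop:key} (iii),
all angles $\theta_{ij}$ with $i\sim j$ are equal.

Consider an isometry of $\R^d$ that maps a facet $F_i\subset\partial P$ onto a
facet $F_{i'}$, and $\nu_i$ to $\nu_{i'}$. A neighbor of $F_i$ is determined by
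the common $(d-2)$-face and the dihedral angle, because it is regular and
congruent to $F_i$. So the isometry maps the neighbors of $F_i$, with their
normals, onto those of $F_{i'}$. By connectedness it preserves $P$. Since the
facets are regular, such isometries act transitively on the flags of $P$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Lower bound}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
By Lemma \ref{lem:mono} we may assume that $P$ has exactly $v$ vertices and $f$
faces, and hence $e$ edges. Let $k_i$ be the number of sides of $F_i$, and set
\[
\omega_i=\omega(Q_i)\,,\qquad
z_i=\Big(\frac{\pi}{k_i},\ \frac{\pi}{k_i}-\frac{\omega_i}{2k_i}\Big)\in D\,,
\qquad z_0=z(v,f)\,.
\]
Since $Q_i$ has at most $k_i$ sides, Lemma \ref{lem:moment} (i) and
\eqref{eq:Tk} give $|Q_i|\geq2k_i\,b(z_i)$. If $Q_i$ has no interior points,
both sides vanish. Furthermore,
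\[
\sum_i2k_i=4e\,,\qquad
\sum_i2k_i\,(z_i-z_0)=\Big(0,\ 4\pi-\sum_i\omega_i\Big)\,.
\]
Let $\gamma=-\partial_\beta b(z_0)>0$. From \eqref{eq:key}, Proposition
\ref{prop:b} and \eqref{eq:B} we obtain
\begin{equation}\label{eq:chain}
\begin{split}
\frac{A^3}{9V^2}&\geq\sum_ic^2a_i\geq\sum_i|Q_i|\geq\sum_i2k_i\,b(z_i)\\
&\geq B(v,f)+\gamma\Big(\sum_i\omega_i-4\pi\Big)+\kappa\sum_i|z_i-z_0|^2\,.
\end{split}
\end{equation}
By Proposition \ref{prop:key} (ii), $\sum_i\omega_i\geq4\pi$. This proves
\eqref{eq:main}.
\end{proof}

\subsection{The case of equality}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
Assume equality in \eqref{eq:main}. By (i) and Lemma \ref{lem:mono}, $P$ has
exactly $v$ vertices and $f$ faces. All inequalities in \eqref{eq:chain} are
then equalities, and $z_i=z_0$ for all $i$. So all $k_i$ are equal, and
$\omega_i=4\pi/f$. By Lemma \ref{lem:moment} (i) the $Q_i$ are congruent
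standard polygons. Also $|Q_i|=c^2a_i$, so $P$ is a Platonic solid by Lemma
\ref{lem:regular}.

Conversely, let $P$ be a Platonic solid with inradius $1$. Then $V=A/3$. Its
surface consists of $4e$ congruent right triangles with $\varphi=2\pi f/(4e)$
and solid angle $4\pi/(4e)$. Their parameter is $z(v,f)$. Hence $A=B(v,f)$ and
$A^3/V^2=9B(v,f)$.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Each $Q_i$ is a simplex or has measure zero. Set $\omega_i=\omega(Q_i)$ for
$i\leq N$, and $\omega_i=0$ for $N<i\leq m$. By Proposition \ref{prop:key},
Lemma \ref{lem:moment} (i) and Jensen's inequality,
\[
\frac{A^d}{(dV)^{d-1}}\geq\sum_{i=1}^Nc^{d-1}a_i\geq\sum_{i=1}^N|Q_i|
\geq\sum_{i=1}^mT_d(\omega_i)\geq m\,T_d\Big(\frac{\sigma_d}{m}\Big)\,.
\]
In the case of equality, the strict convexity and monotonicity of $T_d$ give
$\omega_i=\sigma_d/m$ for all $i\leq m$. Thus $N=m$, the $Q_i$ are congruent
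standard simplices, and $|Q_i|=c^{d-1}a_i$. By Lemma \ref{lem:regular}, $P$ is
regular. Conversely, a regular simplicial polytope with $m$ facets and inradius
$1$ has $A=m\,T_d(\sigma_d/m)$ and $V=A/d$, so it gives equality.
\end{proof}

\section{Proof of the ground state property}\label{sec:ground}

Let $R$ be a Platonic solid with $v$ vertices and $f$ faces, each of them a
$p$-gon. A dilation only changes $\Pi_0$, so we assume that $R$ has inradius
$1$. Let $Q_0\subset\R^2$ be a standard $p$-gon congruent to the faces of $R$.
We set
\[
\omega_0=\omega(Q_0)=4\pi/f\,,\qquad z_0=z(v,f)\,,\qquad
\gamma=-\partial_\beta b(z_0)\,,
\]
and note that $A(R)=f|Q_0|=B(v,f)$. In this section $C$ denotes positive
constants that depend only on $R$.

We identify a $p$-gon $Q$ with its cyclically ordered tuple of vertices in
$\R^{2p}$. Let $\rho(Q)$ be its distance from the set of rotated copies of
$Q_0$. If $\rho(Q)$ is small and
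$Q=\{y:y\cdot\eta_j\leq s_j,\ j=1,\dots,p\}$ with unit vectors $\eta_j$, we
define
\[
\hat Q=\{y:y\cdot\eta_j\leq\arctan s_j,\ j=1,\dots,p\}\,,\qquad
\Phi(Q)=2\sqrt{|Q|\,|\hat Q|}\,.
\]

\begin{lemma}\label{lem:local}
There are $\varepsilon>0$ and $\lambda\in\R$ such that every $p$-gon $Q$ with
$\rho(Q)<\varepsilon$ satisfies
\begin{align}
|Q|&\geq|Q_0|+\gamma\,(\omega(Q)-\omega_0)+C^{-1}\rho(Q)^2\,,\label{eq:loc1}\\
\Phi(Q)&\geq\Phi(Q_0)+\lambda\,(\omega(Q)-\omega_0)-C\rho(Q)^2\,.
\label{eq:loc2}
\end{align}
\end{lemma}

\begin{proof}
For small $\rho(Q)$, the segments from $0$ to the vertices and the
perpendiculars from $0$ to the sides divide $Q$ into $2p$ right triangles.
Their parameters $\zeta_1,\dots,\zeta_{2p}$ are close to $z_0$, and
\[
\sum_l(\zeta_l-z_0)=(0,\ \omega_0-\omega(Q))\,,\qquad|Q|=\sum_lb(\zeta_l)\,.
\]
Up to a common rotation, the vertices of $Q$ are smooth functions of the
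$\zeta_l$. Hence $\rho(Q)^2\leq C\sum_l|\zeta_l-z_0|^2$, and Proposition
\ref{prop:b} gives \eqref{eq:loc1}.

The functions $\Phi$ and $\omega$ are smooth near $Q_0$ and invariant under
$O(2)$. For \eqref{eq:loc2} we may therefore assume that $Q_0$ is the rotated
copy nearest to $Q$. The dihedral symmetry group of $Q_0$ acts linearly on
$\R^{2p}$, by applying the isometry and relabeling the vertices so that $Q_0$
is fixed. Its fixed subspace is the line $\R Q_0$. The differentials of $\Phi$
and $\omega$ at $Q_0$ are invariant under this action. By averaging over the
group, they are determined by their restrictions to $\R Q_0$. Since the
restriction of $\mathrm d\omega(Q_0)$ is not zero, we have
$\mathrm d\Phi(Q_0)=\lambda\,\mathrm d\omega(Q_0)$ for some $\lambda$. Taylor's
formula for $\Phi-\lambda\omega$ yields \eqref{eq:loc2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ground}]
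For $P\in\A_R$ let $\delta=V(R)-V(P)$. By Theorem \ref{thm:main},
$\delta\geq0$, and $\delta=0$ only if $P$ is congruent to $R$. It suffices to
show that
\begin{equation}\label{eq:goal}
\F(P)\geq\F(R)-C\delta\,,
\end{equation}
since then the theorem holds with $\Pi_0=C$. As $\F\geq0$, we need to prove
\eqref{eq:goal} only for $\delta$ below a threshold depending on $R$. For such
$\delta$,
\begin{equation}\label{eq:small}
\frac{A(P)^3}{9V(P)^2}\leq B(v,f)+C\delta\,,\qquad
c\leq\frac{A(P)}{3V(P)}=\frac{V(R)}{V(P)}\leq1+C\delta\,.
\end{equation}

\emph{Step 1.} By \eqref{eq:small}, Theorem \ref{thm:main} (i) and Lemma
\ref{lem:mono}, $P$ has exactly $v$ vertices and $f$ faces if $\delta$ is
small. Then \eqref{eq:chain} gives, for every $i$,
\[
|z_i-z_0|^2\leq C\delta\,,\qquad0\leq|Q_i|-2k_i\,b(z_i)\leq C\delta\,.
\]
Hence $k_i=p$ for small $\delta$. Moreover $\omega_i\to\omega_0$ and
$|Q_i|\to|Q_0|$ as $\delta\to0$, uniformly in $P$. By Lemma \ref{lem:moment}
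(ii), every $Q_i$ is a $p$-gon with $\rho(Q_i)<\varepsilon$ once $\delta$ is
small enough.

\emph{Step 2.} By \eqref{eq:key} and \eqref{eq:small} we have
$\sum_i|Q_i|\leq f|Q_0|+C\delta$. Summing \eqref{eq:loc1} over the faces, we
find
\[
\gamma\Big(\sum_i\omega_i-4\pi\Big)+C^{-1}\sum_i\rho(Q_i)^2\leq C\delta\,.
\]
Both terms on the left are non-negative, so each is at most $C\delta$. Summing
\eqref{eq:loc2} now gives
\begin{equation}\label{eq:Phi}
\sum_i\Phi(Q_i)\geq f\,\Phi(Q_0)-C\delta\,.
\end{equation}

\emph{Step 3.} We distribute each angle $\theta_{ij}$ between the two adjacent
faces by Proposition \ref{prop:key} (iii). Then we apply Theorem \ref{thm:BM}
(ii) to $F_i$ and $\hat Q_i$, and use $c^2a_i\geq|Q_i|$. This gives
\[
c\,\F(P)=2c\sum_i\sum_{j\sim i}\ell_{ij}\arctan s_{ij}
\geq4c\sum_i\sqrt{a_i|\hat Q_i|}\geq2\sum_i\Phi(Q_i)\,.
\]
Let $\theta_0$ be the angle between adjacent normals of $R$. Then $Q_0$ has
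inradius $\tan(\theta_0/2)$, and $\hat Q_0$ has inradius $\theta_0/2$. So
$\Phi(Q_0)$ is $\theta_0/2$ times the perimeter of $Q_0$, and
$2f\,\Phi(Q_0)=\F(R)$. With \eqref{eq:Phi} and \eqref{eq:small} we conclude
that
\[
(1+C\delta)\,\F(P)\geq\F(R)-C\delta\,,
\]
which implies \eqref{eq:goal}.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:b}}

\begin{proof}[Proof of Proposition \ref{prop:b}]
The function $b$ is smooth on $(0,\pi/2)^2$. With $u=\tan\varphi$ and
$t=\cot\beta$,
\[
b=\frac{u\,(u^2t^2-1)}{2(1+u^2)}\,,\qquad
\partial_\varphi=(1+u^2)\,\partial_u\,,\qquad
\partial_\beta=-(1+t^2)\,\partial_t\,.
\]
Hence $\partial_\beta b=-u^3t(1+t^2)/(1+u^2)<0$, and
\begin{align*}
\partial_\varphi^2b&=\frac{u}{1+u^2}\,\big((u^4+2u^2+3)t^2+2\big)\,,\\
\partial_\varphi\partial_\beta b&=-\frac{u^2}{1+u^2}\,(u^2+3)\,t\,(1+t^2)\,,\\
\partial_\beta^2b&=\frac{u^3}{1+u^2}\,(1+t^2)(1+3t^2)\,.
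\end{align*}
The identity
\[
\big((u^4+2u^2+3)t^2+2\big)(1+3t^2)-(u^2+3)^2\,t^2(1+t^2)=2\,(u^2t^2-1)^2
\]
shows that
\[
\det\nabla^2b=\frac{2u^4(1+t^2)\,(u^2t^2-1)^2}{(1+u^2)^2}\,.
\]
The diagonal entries of $\nabla^2b$ are positive. So $b$ is convex on $D$, and
its Hessian is positive definite in the interior of $D$, where $ut>1$.

Let $g(z)=b(z)-b(z_0)-\nabla b(z_0)\cdot(z-z_0)$. There are $r,\kappa'>0$ such
that $g(z)\geq\kappa'|z-z_0|^2$ for $|z-z_0|\leq r$. By convexity,
$g(z)\geq\kappa'r|z-z_0|$ for all other $z\in D$. Since $D$ is bounded, the
proposition follows.
\end{proof}

\end{document}
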